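\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\sR}{\mathscr R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Xb}{\bar X}
\newcommand{\Fb}{\bar F}
\newcommand{\kb}{\bar\kappa}
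\newcommand{\lh}{\hat\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{The FENE dumbbell polymer model: non-uniqueness of weak solutions in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier-Stokes equations coupled with the Fokker-Planck equation for FENE dumbbells, with the full velocity gradient in the drift, in a two-dimensional bounded domain such as a disc. We show that weak solutions of finite free energy are not unique when the coupling constant is large. There is no external force, the initial free energy can be arbitrarily small, and the solutions verify the free energy equality. The mechanism is the buckling of a thin self-similar strut made of fully stretched dumbbells.
\end{abstract}

\section{Introduction}

In the kinetic theory of dilute polymer solutions \cite{BCAH}, a macromolecule is represented by two beads joined by a spring. The solvent stretches the springs, and their tension is returned to the solvent as an extra stress. In Warner's FENE model \cite{War} the springs have a maximal length. This makes the stress square integrable, so the momentum equation is a Navier-Stokes equation with a force in $L^2_tH^{-1}_x$. In dimension two such an equation has exactly one solution of finite energy, by the theorem of Ladyzhenskaya and of Lions and Prodi. It is natural to ask whether the coupled system has the same property.

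Let $\Omega\subset\R^2$ be a smooth bounded domain and $D$ the unit disc. For $k>1$, let $M(q)$ be the probability density on $D$ proportional to $(1-|q|^2)^k$, and set $V=-\log M$. The unknowns are the velocity $u(t,x)$, the pressure $p(t,x)$ and the density $\psi(t,x,q)$. They solve
\begin{gather}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\beta\dive\tau,\qquad
\tau=\int_D q\otimes\nabla V\,\psi\,dq,\label{ns}\\
\partial_t\psi+u\cdot\nabla_x\psi+\dive_q(\nabla u\,q\,\psi)
=\dive_q\Bigl(M\nabla_q\frac\psi M\Bigr),\label{fp}\\
\dive u=0,\qquad u|_{\partial\Omega}=0,\qquad \psi\ge0,\qquad\int_D\psi\,dq=1.\label{bc}
\end{gather}
We have chosen the units of time and length so that only the coupling constant $\beta>0$ remains. In the notation of Busuioc, Ciuperca, Iftimie and Palade \cite{BCIP}, $k=NR^2/2$ and $\beta=4k(1-\gamma)/(N\,\mathrm{We})$. Setting
\[
\cH=\int_D\psi\log\frac\psi M\,dq,\qquad
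\cI=\int_D\Bigl|\nabla_q\log\frac\psi M\Bigr|^2\psi\,dq,\qquad
\mathcal F=\int_\Omega\Bigl(\frac{|u|^2}2+\beta\cH\Bigr)dx,
\]
the balance of the free energy $\mathcal F$ reads
\begin{equation}\label{free}
\mathcal F(t)+\int_0^t\!\!\int_\Omega\bigl(|\nabla u|^2+\beta\cI\bigr)=\mathcal F(0).
\end{equation}

Existence and uniqueness of strong solutions are known in the following situations:
\begin{itemize}
\item locally in time, see \cite{ZZ,Mas08,KP};
\item globally for data near the equilibrium $(0,M)$ in a Sobolev norm, see \cite{Mas08} for the whole space and \cite{BCIP} for planar bounded domains with small coupling;
\item globally in the plane for the corotational model, where $\nabla u$ is replaced in \eqref{fp} by its skew-symmetric part, see \cite{LZZ,Mas08}.
\end{itemize}
Global weak solutions for large data were constructed by Lions and Masmoudi \cite{LM} in the corotational case, by Barrett and S\"uli \cite{BS} in the presence of diffusion in $x$, and by Masmoudi \cite{Mas13} for \eqref{ns}--\eqref{bc}. Their uniqueness was recorded as unknown in \cite{BCIP}. To our knowledge it has remained open.

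The goal of this paper is to show that uniqueness fails. Admissible data and weak solutions are those of \cite{Mas13}; the definitions are recalled in Section \ref{sec2}.

\begin{theorem}[non-uniqueness]\label{main}
There exists an absolute constant $\beta_0$ with the following property. Let $k>1$, $\beta\ge\beta_0$, and assume that $0\in\Omega$ and $\Omega=-\Omega$. For every $\ep>0$ there is an admissible datum $(u_0,\psi_0)$ with
\[
\mathcal F(0)<\ep,\qquad \psi_0/M\in L^p(\Omega\times D)\quad\text{for all }p<\infty,
\]
for which \eqref{ns}--\eqref{bc} has two global weak solutions with different velocities. Both verify the equality \eqref{free}.
\end{theorem}

This follows from a more precise statement about one explicit datum.

\begin{theorem}\label{precise}
Under the same assumptions, let $(u_0,\psi_0)$ be the datum constructed in Section \ref{sec3}. At least one of the following holds.
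\begin{itemize}
\item[(a)] There is a continuum of weak solutions with datum $(u_0,\psi_0)$ and pairwise different velocities.
\item[(b)] There is a sequence of admissible data, with Lipschitz velocity and bounded $\psi/M$, which converges to $(u_0,\psi_0)$ in $L^2\times L^1$ and in free energy, and each term of which has two weak solutions with different velocities.
\end{itemize}
\end{theorem}

Deriving non-uniqueness from an unstable self-similar flow is the strategy of Jia and \v Sver\'ak \cite{JS} and of Vishik \cite{Vis}. For the three-dimensional Navier-Stokes equations it was carried out with a force in \cite{ABC}, and without a force, by a computer-assisted argument, in \cite{HWY}. For a Newtonian fluid in the plane it can only succeed outside the energy class, see \cite{MS}. Here both the drive and the instability come from the polymer.

We use three classical observations. In a strong flow, a fully stretched dumbbell acts as a viscous fibre \cite{Hin}. A variable viscosity can concentrate a gradient at a point, as in the example of Meyers \cite{Mey}. A thin, very viscous sheet buckles under compression \cite{Bio,BNT}. The initial length of a dumbbell decides when it becomes taut, so $\psi_0$ can prescribe a viscosity which increases along the trajectories. We choose it to amplify a flow of finite energy into a self-similar flow which compresses a slender strut. We then compare arbitrary weak solutions with this approximate solution and conclude by a degree argument.

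The paper is organized as follows. Section \ref{sec2} contains the functional framework. We construct the approximate solution in Section \ref{sec3} and prove its instability in Section \ref{sec4}. The estimates for weak solutions and the proofs of the theorems are in Section \ref{sec5}. The last section discusses the hypotheses.

\section{Notations and functional framework}\label{sec2}

We write $(\nabla u)_{ij}=\partial_ju_i$, $\sE u$ for its symmetric part, $\dev$ for the traceless part of a matrix, $J=\operatorname{diag}(1,-1)$, $\nabla^\perp=(\partial_2,-\partial_1)$ and $\jb s=(1+s^2)^{1/2}$. The matrix field $\Ai\varphi=-4\operatorname{cof}\nabla^2\varphi$ is symmetric and divergence free, and $\dev\Ai(x_1^2/2)=2J$.

An odd vector field $w=\nabla^\perp\varphi$ has mean zero on every circle centered at $0$. Hence, for every radial weight $\chi\ge0$ and with the normalization $\varphi(0)=0$,
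\begin{equation}\label{hardy}
\int\chi\frac{|w|^2}{|x|^2}\le\int\chi|\nabla w|^2,\qquad
\int_{|x|<R}\frac{\varphi^2}{|x|^4}\le\int_{|x|<R}\frac{|w|^2}{|x|^2}.
\end{equation}
The second inequality is Hardy's inequality on rays.

A datum is \emph{admissible} if $u_0\in L^2(\Omega)$ is divergence free and tangent to the boundary, $\psi_0(x,\cdot)$ is a probability density, and
\begin{equation}\label{log2}
\iint_{\Omega\times D}\psi_0\log^2\frac{\psi_0}M<\infty.
\end{equation}
A \emph{weak solution} is a distributional solution of \eqref{ns}--\eqref{bc}, weakly continuous in time, with $u\in L^\infty_tL^2_x\cap L^2_tH^1_0$, $\cH\in L^\infty_tL^1_x$ and $\cI\in L^1_{t,x}$. We use the existence theorem of \cite{Mas13} together with the weak compactness result by which it is proved there.

\begin{theorem}[Masmoudi]\label{masm}
Every admissible datum has a global weak solution. Suppose that a sequence of admissible data converges in $L^2\times L^1$, with \eqref{log2} bounded. Then a subsequence of the solutions constructed in \cite{Mas13} converges weakly to a weak solution with the limit datum.
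\end{theorem}

Since $k>1$, Hardy's inequality (see \cite{Mas13}) gives $\sqrt\psi\in H^1_0(D)$ and $\int|\nabla V|^2\psi+\|\sqrt\psi\|^2_{H^1}\lesssim1+\cI$. An integration by parts, and the inequalities of Jensen and Sobolev, then yield
\begin{equation}\label{basic}
\tau-I=\int_D\nabla_q\log\frac\psi M\otimes q\,\psi\,dq,\qquad
|\tau-I|^2\le\cI,\qquad \cH\lesssim\log(2+\cI).
\end{equation}

\begin{lemma}\label{lagr}
Let $(u,\psi)$ be a weak solution, $X$ the measure preserving DiPerna-Lions flow of $u$, and $\kappa=\nabla u(t,X(t,y))$. For almost every $y$, the density $\psi(t,X(t,y),\cdot)$ is the law at time $t$ of a weak solution of
\begin{equation}\label{sde}
dq=(\kappa q-\nabla V(q))\,dt+\sqrt2\,dW,
\end{equation}
and along the trajectory $\frac d{dt}\cH=\tau:\kappa-\cI$. In particular \eqref{free} holds.
\end{lemma}

\begin{proof}
The moments of $\psi$ against a countable dense set of test functions of $q$ are bounded solutions of transport equations with sources in $L^2$. By \cite{DL} they can be integrated along $X$. So for almost every $y$ the density solves the continuity equation in $q$ with velocity $\kappa q-\nabla_q\log(\psi/M)$, and $\int_0^T(|\kappa|^2+\cI)\,dt<\infty$. The bound on $\int|\nabla V|^2\psi$ allows test functions which do not vanish on $\partial D$.

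The first assertion is now the superposition principle \cite[Theorem 2.5]{Tre}, which only requires the drift to be integrable against the solution. The second is the chain rule for the displacement convex functional $\cH$ along a curve with square integrable velocity and slope \cite[Sections 10.1.2 and 10.4]{AGS}. We integrate it in $y$ and add the energy equality for \eqref{ns}, which holds in dimension two because $\tau\in L^2$ locally in time. This gives \eqref{free}.
\end{proof}

\section{Construction of an approximate solution}\label{sec3}

\paragraph{Taut dumbbells.}
For short times and large $\kappa$, the spring in \eqref{sde} only serves to keep $q$ in $D$. If $F'=\kappa F$ and $F(0)=I$, the corresponding motion is
\begin{equation}\label{string}
q^0(t)=\frac{F(t)q_0}{\max\bigl(1,\sup_{t'\le t}|F(t')q_0|\bigr)}.
\end{equation}
While $|q^0|=1$ the dumbbell exerts the stress $(n\cdot\kappa n)\,n\otimes n$, where $n=q^0/|q^0|$. This approximation will be justified in Section \ref{sec5}. We first describe which stresses it can produce.

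Fix a smooth probability measure $\mathsf m_+$ on the unit circle, supported within $1/100$ of the angle $\pi/8$. Let $\mathsf m_-$ be its mirror image in the first axis. Given a velocity $U$ with flow $\Xb$, we set
\[
\Dt=\partial_t+U\cdot\nabla,\quad \Fb=\nabla_y\Xb,\quad \kb=\nabla U(t,\Xb),\quad
\bar n=\frac{\Fb n_0}{|\Fb n_0|},\quad \bar e=\bar n\cdot\kb\bar n .
\]
We identify functions of the label $y$ with functions of $x=\Xb(t,y)$.

\begin{lemma}\label{repr}
There is an absolute constant $\ep_0>0$ with the following property. Let $\Sigma$ be a symmetric matrix field and let $\lambda,\mu$ be positive functions. Set $\sK=\nabla U/\lambda$ and $\sZ=\dev\Sigma/(2\lambda)-\mu J$. Assume that on some open set
\begin{equation}\label{cone}
|\Fb-I|+|\sK-J|+\frac{|\sZ|}\mu\le\ep_0,\qquad
|\Dt\sZ|+\mu(\lambda+|\Dt\sK|)\le\ep_0\,\Dt\mu .
\end{equation}
Then there are unique functions $c_\pm$ such that, up to a multiple of $I$,
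\begin{equation}\label{sigma}
\Sigma=\sum_\pm c_\pm\int\bar e\,\bar n\otimes\bar n\,d\mathsf m_\pm(n_0).
\end{equation}
Moreover $c_\pm\asymp\mu$ and $\Dt c_\pm\asymp\Dt\mu$.
\end{lemma}

\begin{proof}
For $(\Fb,\sK)=(I,J)$ the traceless parts of the two integrals are independent, and their sum is a positive multiple of $J$. Hence $c_\pm=l_\pm(\mu J+\sZ)$, where the linear forms $l_\pm$ depend smoothly on $(\Fb,\sK)$ and $l_\pm(J)\asymp1$. It remains to differentiate and to use $|\Dt\Fb|\lesssim\lambda$.
\end{proof}

\paragraph{The self-similar strut.}
Let $h>0$ be small. Until $h$ is fixed, the constants do not depend on it. We set
\[
\Gamma=h^{-1/8},\quad v=\Gamma h^2,\quad L=h^{-1/2},\quad
r(t)=t^{51/100},\quad Y=\frac x{r(t)},\quad s=\frac1L\log\frac1{|Y|}.
\]
Let $\Psi(s)>0$ be smooth, equal to $1$ for $|s|\le1$ and to $s^{-2}$ for $|s|\ge2$. Let $g(s)$ increase from $0$ to $1$, with $g'$ proportional to $\jb s^{-3/2}$. Let $f$ be smooth, even, nonincreasing on $\R_+$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, with $|f'|\lesssim f^{99/100}$. Let $\phi$ be the even function with $\phi''=f$ which is proportional to $|z|$ for $|z|\ge1$. Then $0\le\phi-z\phi'\lesssim f$.

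The strut has half-width $H=h\jb{Y_2}$. We define
\[
\Phi(Y)=h^{-2}\bigl(H\phi(Y_1/H)-h\phi(0)\bigr),\qquad
m=1+\partial_1^2\Phi=1+\frac{f(Y_1/H)}{h^2H}.
\]
The function $m$ is nonincreasing along rays, and
\begin{equation}\label{mprop}
m\le2h^{-3},\qquad |\partial_1\partial_2\Phi|+|\partial_2^2\Phi|\lesssim h(m-1),\qquad
\frac{|f'(Y_1/H)|}{h^2H}\lesssim h^{-1/20}m .
\end{equation}
The velocity, the total stress and the polymer stress are given by
\begin{gather*}
\Lambda=\frac{v\Psi(s)}t,\qquad \lambda=\frac\Lambda{1+g(s)},\qquad
\varphi^\sharp=\frac{x_1^2}2+r^2\Phi(Y),\\
U^\infty=\nabla^\perp(\lambda x_1x_2),\qquad
\sigma=\Ai(\Lambda\varphi^\sharp),\qquad
\Sigma^\infty=\sigma-2\sE U^\infty .
\end{gather*}
Clearly $-\Delta U^\infty=\dive\Sigma^\infty$.

\begin{lemma}\label{strut}
For small $h$, conditions \eqref{cone} hold for $(U^\infty,\Sigma^\infty)$ on $\{t>0,\ x\ne0\}$, with $\mu=\mu^\infty:=(1+g)m-1$ and with $\ep_0/2$ in place of $\ep_0$. Moreover
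\begin{equation}\label{sigb}
|t\sigma|\lesssim vm,\qquad |t\Dt(t\sigma)|\lesssim h^{-1/20}vm,\qquad t\Dt c_\pm\lesssim h^{-1/20}m .
\end{equation}
\end{lemma}

\begin{proof}
Along a trajectory $\int_0^\infty\lambda\,dt\lesssim vL$, so $\Fb-I=O(vL)$. Since $\partial_tm\ge0$ and $|U^\infty_i|\lesssim\lambda|x_i|$, the relations \eqref{mprop} give
\begin{equation}\label{margin}
\mu\gtrsim m\jb s^{-1/2},\qquad
t\Dt\mu\ge\frac{cm}{L\jb s^{3/2}}-\frac{Cvh^{-1/20}m}{\jb s^{2}}\gtrsim\frac m{L\jb s^{3/2}} .
\end{equation}
In particular $\mu\lambda\ll\Dt\mu$. The other errors are of three kinds.

First, derivatives may fall on $\lambda$ in $U^\infty$, or on $\Lambda$ in $\Ai(\Lambda x_1^2/2)$. This produces $\sK-J$ and a part of $\sZ$. These terms depend only on $s$ and on the polar angle. They are $O((L\jb s)^{-1})$, and their derivatives $t\Dt$ are $O((L\jb s)^{-2})$.

Second, derivatives may fall on $\Lambda$ in $\Ai(\Lambda r^2\Phi)$. These terms vanish for $|s|\le1$. For $s\le-1$ they are $O(h^{-C}e^{-L|s|})$, together with their derivatives. For $s\ge1$, up to an error of the same size, $\Phi$ can be replaced by a quadratic form with coefficients $O(m)$. We obtain $O(m)$ times a term of the first kind.

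Third, $\partial_1\partial_2\Phi$ and $\partial_2^2\Phi$ contribute $O(h(m-1))$ to $\sZ$. The derivative $t\Dt$ of this term is $O(h^{19/20}m)$ for $|s|\le1$, and $O(hmg'/L+h^{-C}e^{-L|s|})$ for $|s|\ge1$.

Since $L=h^{-1/2}$ and $\mu\ge m-1$, relation \eqref{margin} shows that all these errors verify \eqref{cone} with a constant tending to zero with $h$. The same computation gives \eqref{sigb}.
\end{proof}

We now fix $h$, so small that Lemma \ref{strut} and Proposition \ref{unstable} below hold. It is an absolute constant. Outside the proofs of Lemma \ref{korn} and Proposition \ref{unstable}, constants may from now on depend on $h$.

\paragraph{Matching with a flow of finite energy.}
The strut lives at the scale $r(t)\ll\sqrt t$, where inertia is weak. We connect it at the scale $\sqrt t$ to a solution of the Navier-Stokes equations. Let $\ell=\log(1/t)$, and let $\lambda_0(t)$ and $g_0(t)$ be the values of $\lambda$ and $g$ at $|x|=\sqrt t$. Then
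\[
t\lambda_0\asymp\ell^{-2},\qquad g_0\asymp\ell^{-1/2}.
\]
With a small constant $c_0$, we set $\omega=|x|/(c_0\sqrt t)$, $t_y=|y|^2/(2c_0^2)$ and $\varrho=|x|+\sqrt t$. Let $\lh=\lambda$ for $|x|\le\sqrt t$ and $\lh=\varrho^{-2}\jb{\log\varrho}^{-2}$ elsewhere. We have
\begin{equation}\label{lhat}
\sup t\lh+\sup_t\int_\Omega\lh\,dx+\sup_x\int_0^{1/2}\lh\,dt+\int_0^{1/2}\!\!\int_\Omega\lh^2<\infty ,
\end{equation}
the suprema being taken over $t\le1/2$.

\begin{proposition}\label{approx}
There are $T>0$, an odd divergence free field $U$ compactly supported in $\Omega$, and an even symmetric field $\Sigma$, defined for $0<t\le2T$, with the following properties.
\begin{itemize}
\item[(i)] $\partial_tU+U\cdot\nabla U-\Delta U+\nabla p=\dive(\Sigma+\Sigma')$ with $\Sigma'$ bounded. As $t\to0$, $U(t)$ converges in $L^2$ to a field $u_0$, whose norm can be taken arbitrarily small.
\item[(ii)] $|\Fb-I|\le\ep_0$. The fields $\nabla U$ and $\Sigma$, and their derivatives of order at most four with respect to $t\partial_t$ and $|x|\nabla$, are $O(\lh)$.
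\item[(iii)] $\Sigma$ is given by \eqref{sigma}, where $0\le c_\pm\le Ch^{-3}$ with $C$ absolute, $\Dt c_\pm\ge0$, and $c_\pm=0$ for $\omega\ge1$. The function $t\Dt c_\pm$ is bounded, and tends to $0$ when $t\to0$ and $|s|\to\infty$.
\item[(iv)] Let $n_0$ be in the support of $\mathsf m_\pm$ and $t_y\le2T$. For $t\ge t_y$ we have $\bar e\asymp\lh$ and $\partial_t\bar e\le0$. For $t\le t_y$ we have $|\Fb(t)n_0|\le|\Fb(t_y)n_0|$.
\item[(v)] Take $t_*$ and $r(t_*)$ as units of time and length. As $t_*\to0$, the quantities $\nabla U,\Sigma,\Xb,\Fb,c_\pm$ converge to those of Lemma \ref{strut} in $C^2_{loc}(\{t>0,\ x\ne0\})$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The outer flow.} Let $\Theta=\exp(-\omega^2/(1-\omega^2))$ for $\omega<1$, and $\Theta=0$ otherwise. Let $U^0$ solve the Navier-Stokes equations in $\R^2$ with force $\dive\Sigma^0$ and datum $u_0$, where
\[
\Sigma^0=2\lambda_0g_0\Theta J,\qquad
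u_0=\nabla^\perp\Bigl(\mathcal A(|x|)\frac{x_1x_2}{|x|^2}\Bigr),\qquad
\mathcal A(\sqrt t)=\frac{t\lambda_0(1-k_2g_0)}{k_1}\ \text{ for small }t .
\]
The function $\mathcal A$ is cut off smoothly at an arbitrarily small radius, and $k_1,k_2$ are fixed below. As $\mathcal A\asymp\log^{-2}|x|$, the norm $\|u_0\|_{L^2}$ is small.

All the bounds in this step also hold for any fixed number of derivatives $t\partial_t$ and $\varrho\nabla$. The heat flow of $u_0$ is $O(\varrho^{-1}\jb{\log\varrho}^{-2})$. The kernel of $e^{t\Delta}\mathbb P\dive$ is $O(\varrho^{-3})$, $\mathbb P$ being the Leray projector. Therefore the Duhamel operator maps stresses $O(\varrho^{-2}\jb{\log\varrho}^{-j})$ to velocities $O(\sqrt t\,\varrho^{-2}\jb{\log\varrho}^{-j})$. For the derivatives, one differentiates the source within parabolic distance $\varrho/10$ of the point, and the kernel elsewhere. Since $\sqrt t\,\varrho^{-1}\jb{\log\varrho}^{-2}\to0$ uniformly as $t\to0$, Picard iteration converges for a short time. It gives $U^0=O(\varrho^{-1}\jb{\log\varrho}^{-2})$, with a nonlinear part $O(\varrho^{-1}\jb{\log\varrho}^{-4})$.

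By symmetry with respect to the axes, $\nabla U^0(t,0)=\lambda^0(t)J$. The amplitudes $\mathcal A$ and $t\lambda_0g_0$ vary logarithmically, so scaling in the two linear integrals gives
\[
t\lambda^0=k_1\mathcal A(\sqrt t)+k_2\,t\lambda_0g_0+O(t\lambda_0/\ell).
\]
Here $k_1$ is the integral of $x_1^2x_2^2/(4|x|^2)$ against the heat kernel at time $1$, so $k_1>0$, and $k_2$ depends only on $c_0$. This fixes $k_1$ and $k_2$. We obtain, for $|x|\le\sqrt t$,
\begin{equation}\label{center}
\lambda^0=\lambda_0\bigl(1+O(1/\ell)\bigr),\qquad
\nabla U^0=\lambda^0J+O(\lambda_0|x|^2/t).
\end{equation}
The forced and nonlinear parts are $o(\lambda_0)$. So for small $t$ the last constant is absolute.

\emph{Gluing.} Let $\vartheta(\omega)$ be a cut-off equal to $1$ for $\omega\le\frac14$ and supported in $\omega<\frac12$. We set
\begin{gather*}
U^1=\nabla^\perp\bigl(\vartheta(\lambda-\lambda^0)x_1x_2\bigr),\qquad U=U^0+U^1,\\
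\Sigma=\Sigma^0+\Ai\Bigl(\vartheta\Bigl[\Lambda\varphi^\sharp-(\lambda^0+\lambda_0g_0)\frac{x_1^2}2\Bigr]\Bigr)
-2\sE U^1+U\otimes U-U^0\otimes U^0+\mathsf R .
\end{gather*}
Here $\mathsf R$ is symmetric and $\dive\mathsf R=\partial_tU^1$. To construct it, decompose the stream function of $\partial_tU^1$ on dyadic annuli in $\omega$. Each piece has mean zero, so its velocity is orthogonal to the rigid motions. It is thus the divergence of a symmetric field supported in the same annulus, with scale invariant bounds. Hence $\mathsf R$ is supported in $\omega\le\frac12$, and is bounded by $|x|^2$ times the local size of $\partial_t(\vartheta(\lambda-\lambda^0))$. The equation in (i) holds in $\R^2$ with $\Sigma'=0$.

We check \eqref{cone} in $\omega<1$ for small $t$. For $\omega\le\frac14$ we have, modulo $I$,
\[
\nabla U=\nabla U^\infty+O(c_0^2\omega^2\lambda_0),\qquad
\Sigma=\Sigma^\infty-2\lambda_0g_0(1-\Theta)J+U\otimes U-U^0\otimes U^0+\mathsf R .
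\]
In each of the following zones, the stated bounds also hold for the derivatives $t\Dt$.
\begin{itemize}
\item If $\omega\le1/\ell$, take $\mu=\mu^\infty$. The new terms in $\sK$ and $\sZ$ are $O(\omega^2(1+\lambda_0/\lambda))$. Since $\jb s\lesssim\ell+|\log\omega|$ and $\lambda_0/\lambda\lesssim\jb s^2/\ell^2$, they are $o(\jb s^{-3/2})$. We conclude by \eqref{margin}.
\item If $1/\ell\le\omega\le\frac14$, take $\mu=\mu^\infty-g_0(1-\Theta)\asymp g_0$. This adds to $t\Dt\mu$ a term comparable to $g_0\omega^2$. Here $\lambda/\lambda_0=1+O(\ell^{-1}\log\ell)$, so the new terms in $\sZ$ are $O(\omega^2\ell^{-1}\log\ell)=o(g_0\omega^2)$. The new terms in $\sK$ are $O(c_0^2\omega^2)$, which is acceptable for small $c_0$.
\item If $\frac14\le\omega<1$, take $\mu=g_0\Theta$, so that $t\Dt\mu\gtrsim\mu$. Here $\sK-J=O(c_0^2+1/\ell)$. By \eqref{center}, all the terms of $\Sigma$ other than $\Sigma^0$ are $O(\lambda_0/\ell)$, and they are supported where $\Theta\gtrsim1$. So $\sZ=o(\mu)$ and $\Dt\sZ=o(\Dt\mu)$.
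\end{itemize}
Lemma \ref{repr} now gives (iii), after adding a multiple of $I$ to $\Sigma$. Properties (ii) and (v) follow from the formulas. For $\Fb$ we use that, in the units of (v), the integral of $\lh$ over $(0,t_0)$ is $O(|\log t_0|^{-1})+o(1)$ on compact sets of labels $y\ne0$.

For $t\ge t_y$ we have $t\Dt\log\lambda=-1+O(1/L)$, while $\sK-J$, $t\Dt\sK$ and $t\partial_t\bar n$ are small. This proves the first part of (iv). By \eqref{center}, $\bar e\gtrsim\lambda_0$ already for $t\ge C_1|y|^2$, with $C_1$ absolute. Between $C_1|y|^2$ and $t_y$, the quantity $\log|\Fb n_0|$ thus increases by at least $c\mathcal A(|y|)\log(1/c_0)$. Before $C_1|y|^2$ it varies by at most $C\mathcal A(|y|)$. Both constants are absolute, so the second part of (iv) holds for small $c_0$.

Finally we cut off the stream function of $U$ inside $\Omega$, away from the support of $u_0$. Away from the origin, $U^0$ and its space derivatives are bounded. So is $\partial_tU^0$, by the equation and the $L^1$ bound on $U^0\otimes U^0-\Sigma^0$. The cut-off therefore only creates a bounded error $\Sigma'$.
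\end{proof}

\paragraph{The initial datum.}
By (iv), the dumbbell
\[
q_0=n_0/|\Fb(t_c,y)n_0|,\qquad t_c\ge t_y,
\]
moving according to \eqref{string} with $F=\Fb$, becomes taut at the time $t_c$ and then stays taut. Let $\nu_y$ be the image under $(t_c,n_0)\mapsto q_0$ of the positive measure
\[
\sum_\pm\partial_tc_\pm(t_c,y)\,dt_c\,d\mathsf m_\pm(n_0),
\]
cut off smoothly between $t_c=T$ and $t_c=2T$. Its mass is at most $\beta_0:=2Ch^{-3}$. Fix a smooth probability density $\psi_*$ supported in $|q|\le\frac12$. For $\beta\ge\beta_0$ we define
\[
\psi_0(y,\cdot)=\frac{\nu_y}\beta+\Bigl(1-\frac{\nu_y(D)}\beta\Bigr)\psi_*\quad\text{if }|y|<\sqrt T,
\qquad \psi_0(y,\cdot)=M\quad\text{otherwise}.
\]
On the support of $\nu_y$ we have $t_c\ge\frac32t_y$ and $t_c\bar e(t_c)\gtrsim\log^{-2}|y|$. Thus $\nu_y$ has a smooth density, supported at distance at least $c\log^{-2}|y|$ from $\partial D$, and
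\begin{equation}\label{psi0}
\|\psi_0(y,\cdot)/M\|_{W^{1,\infty}(D)}\lesssim\jb{\log|y|}^C .
\end{equation}
The datum $(u_0,\psi_0)$ is admissible and $\psi_0/M$ belongs to every $L^p$, $p<\infty$. Its free energy is as small as we wish, since we may decrease $T$.

For a matrix $F$ near $I$, and with $n=Fq_0/|Fq_0|$, we introduce the viscosity tensor
\[
\cV(y,F)A=\int_{|Fq_0|\ge1}(n\cdot An)\,n\otimes n\,d\nu_y
=\sum_\pm\int c_\pm(t_F,y)\,(n\cdot An)\,n\otimes n\,d\mathsf m_\pm .
\]
The second formula holds for $F$ near $\Fb(t,y)$, $t_y<t<T$, with $t_F$ defined by $|\Fb(t_F)n_0|=|Fn_0|$. For $t\le T$ we have $\Sigma=\cV(y,\Fb)\kb$. We define $\nu_y$ and $\cV$ in the same way for the self-similar flow, without cut-off. The convergence in (v) extends to $\cV$.

We need to know that few dumbbells are close to their time of contact. Let $\mathfrak m(t)=\sup_{t'\le t}\log|\Fb(t')q_0|$.

\begin{lemma}\label{front}
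There is a bounded function $b(t,y)\ge t\lh(t,y)$, which tends to $0$ when $t\to0$ and $|y|/r(t)\to0$ or $\infty$, such that
\[
\lh(t,y)\,\nu_y\{|\mathfrak m(t)|\le z\}\le b(t,y)\,z/t\qquad\text{for all }z>0 .
\]
\end{lemma}

\begin{proof}
Let $A\ge1$ and $t_1=\max(t,t_y)$. If $z\ge At\lh$, the left-hand side is at most $\beta_0z/(At)$. Assume $z\le At\lh$. By (iv), $|\mathfrak m(t)|\gtrsim|\int_{t_1}^{t_c}\lh\,dt'|$. We have $t\lh(t)\lesssim t_1\lh(t_1)$, and $t'\lh(t')\asymp\jb s^{-2}$ for $t'\ge t_y$. If $A=1$, or if $\jb s$ is large compared with $A$, the dumbbells which are counted thus verify $|\log(t_c/t_1)|\lesssim z/(t\lh)\le A$. The left-hand side is then at most $C(z/t)\sup t_c\partial_tc_\pm(t_c)$, the supremum being taken over this range.

The choice $A=1$ shows that $b$ can be taken bounded. In the stated limit the supremum tends to $0$ by (iii), provided $t_1\to0$. If $t_1$ stays away from $0$, then $t\lh\to0$ and no dumbbell is counted. Since $A$ is arbitrary, the lemma follows.
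\end{proof}

\section{Instability of the approximate solution}\label{sec4}

In this section $U,\Sigma,\cV$ are those of the self-similar flow on $\R^2$, and $\cV$ is evaluated at $(y,\Fb)$. A perturbation $w$ of the velocity displaces the particles by $\zeta$ and changes $\Fb$ by $\nabla\zeta\,\Fb$. The linearized problem without inertia is therefore
\begin{equation}\label{lin}
\dive(\nabla w+\cV\nabla w+\cL\zeta)=\nabla p,\qquad
\Dt\zeta-\nabla U\,\zeta=w,\qquad\zeta|_{t=0}=0,
\end{equation}
where
\[
\cL\zeta=\cV(\zeta\cdot\nabla\nabla U)+\partial_F\cV[\nabla\zeta\,\Fb]\,\nabla U-\zeta\cdot\nabla\Sigma .
\]
The fields $w(t)$ and $\zeta(t)$ belong to the space $\mathbb H$ of odd divergence free fields with gradient in $L^2(\R^2)$. The variation of $t_F$ is $\bar n\cdot\sE\zeta\,\bar n/\bar e$. Hence, with absolute constants,
\begin{equation}\label{Lz}
\cL\zeta=\sum_\pm\Dt c_\pm\int(\bar n\cdot\sE\zeta\,\bar n)\,\bar n\otimes\bar n\,d\mathsf m_\pm
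-\zeta\cdot\nabla\Sigma+O\Bigl(\lambda m\Bigl(|\nabla\zeta|+\frac{|\zeta|}{|x|}\Bigr)\Bigr),
\end{equation}
and all three terms are symmetric. We endow $\mathbb H$ with the scalar product
\[
\jb{\zeta,\eta}_t=\int(\nabla\zeta+\cV\nabla\zeta):\nabla\eta,\qquad
\|\zeta\|_t^2\asymp\int m|\sE\zeta|^2 .
\]
The equivalence is uniform in $h$, because $c_\pm\asymp\mu$ and the two families have different directions. By \eqref{hardy}, the push-forward by $\Xb(t)$ is an isomorphism of $\mathbb H$. After pulling back, \eqref{lin} is a linear ordinary differential equation in $\mathbb H$, with a generator of norm $O(1/t)$.

\begin{lemma}\label{korn}
At $t=1$ we have $h^2\int m|\nabla\zeta|^2\le C\|\zeta\|_1^2$. For every $\ep\in(0,1)$ there is an integer $N(\ep)$ such that, for all small $h$, the constant $C$ can be replaced by $C\ep^2$ on a subspace of codimension at most $N(\ep)$.
\end{lemma}

\begin{proof}
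We have to bound $\int f(Y_1/H)|\nabla\zeta|^2/H$. The function $f(Y_1/H)$ is an average of the indicator functions of the sets $\{|Y_1|<a H\}$, $\frac12\le a\le1$. So it suffices to treat one such set. Where $|Y_2|\ge\ep^2h^{-2}$ we have $1/H\le h\ep^{-2}$, which is sufficient.

Divide the remaining range of $Y_2$ into intervals $I$ of length $|I|\asymp\ep\jb{Y_2}^{1/2}\gtrsim H$, and let $S_I$ be the corresponding parts of the set. Let $l_I(\zeta)$ be the mean of $\partial_2\zeta_1$ over $\{|Y_1|<\frac14\min_IH\}\times I$, taken against a smooth bump function of $Y_2$. Korn's inequality on a chain of $|I|/H$ overlapping cells of size $H$ gives
\[
\int_{S_I}\frac{|\nabla\zeta|^2}H\lesssim\frac{|I|^2}{H^2}\int_{S_I}\frac{|\sE\zeta|^2}H+|I|\,l_I(\zeta)^2
\lesssim\ep^2\int_{S_I}\frac{|\sE\zeta|^2}{h^2H}+|I|\,l_I(\zeta)^2 .
\]
We integrate by parts in $l_I$ and use the trace theorem on vertical segments. This bounds $|I|\,|l_I(\zeta)|$ by the $L^2$ norm of $\nabla\zeta$ on a box of size $|I|$. If $|Y_2|\ge\ep^{-6}$, then $|I|\gtrsim\ep^{-2}$ and the last term is acceptable. On the other intervals, whose number depends only on $\ep$, we impose $l_I(\zeta)=0$. The first assertion is the case $\ep=1$, with no condition imposed.
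\end{proof}

\begin{proposition}\label{unstable}
If $h$ is small, \eqref{lin} has a nonzero solution with $\|\nabla w(t)\|_{L^2}=O(t)$ as $t\to0$.
\end{proposition}

\begin{proof}
Since $\dive\sigma=0$ and $\dive\zeta=0$, the field $\sigma\nabla\zeta^T-\zeta\cdot\nabla\sigma$ is divergence free. Hence, for $\eta\in\mathbb H$,
\[
-\int(\zeta\cdot\nabla\sigma):\nabla\eta
=\int(\nabla\zeta\,\sigma):\nabla\eta-\int(\nabla\zeta\,\sigma+\sigma\nabla\zeta^T):\sE\eta .
\]
By \eqref{hardy}, $\int vm(|\nabla\zeta|+|\zeta|/|x|)|\sE\eta|\lesssim vh^{-3/2}\|\zeta\|_t\|\eta\|_t$, and $vh^{-3/2}=h^{3/8}$. Using \eqref{Lz} and \eqref{sigb}, we can write the first equation of \eqref{lin} as
\[
t\jb{w,\eta}_t=Q_t(\zeta,\eta)+O(h^{-1/20}\|\zeta\|_t\|\eta\|_t),\qquad
Q_t(\zeta,\eta)=-t\int(\nabla\zeta\,\sigma):\nabla\eta .
\]
The form $Q_t$ is symmetric. Let $\mathcal K_t$ be the associated self-adjoint operator for $\jb{\cdot,\cdot}_t$. By self-similarity its spectrum does not depend on $t$. Lemma \ref{korn} gives $\|\mathcal K_t\|\lesssim v/h^2=\Gamma$.

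We test $Q_1$ on a bending of the strut. Let $\varphi_0\ne0$ be smooth, even and supported in $1<|Y_2|<2$. Let $\zeta$ have the stream function $\varphi_0(Y_2)+\frac12Y_1^2\varphi_0''(Y_2)$, cut off at $|Y_1|\asymp1$. In the strut, $\sE\zeta=O(h)$ and $\partial_2\zeta_1=\varphi_0''+O(h^2)$. So $\|\zeta\|_1\lesssim1$. On the support of $\zeta$ we have $-\sigma=4vm(e_2\otimes e_2+O(h))$, so $Q_1(\zeta,\zeta)\gtrsim\Gamma$.

The top of the spectrum is thus at least $2c\Gamma$ for some $c>0$. By Lemma \ref{korn} and the min-max principle, the spectrum above $c\Gamma$ consists of a bounded number of eigenvalues. Hence there are $\mu_0\in[c\Gamma,2c\Gamma]$ and an absolute constant $c'>0$ such that the spectrum is at distance at least $c'\Gamma$ from $\mu_0$. The spectral projector $\mathsf P_t$ on $(\mu_0,\infty)$ is nonzero and has finite rank.

For a field transported by the flow we have $\Dt\nabla\zeta=O(\lambda(|\nabla\zeta|+|\zeta|/|x|))$. By \eqref{sigb} and Lemma \ref{korn}, the pulled back forms therefore verify
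\[
\bigl|t\partial_t\|\zeta\|_t^2\bigr|\lesssim h^{-1/20}\|\zeta\|_t^2,\qquad
|t\partial_tQ_t(\zeta,\zeta)|\lesssim h^{-1/20}\Gamma\|\zeta\|_t^2 .
\]
The resolvent formula for $\mathsf P_t$ then gives $\|t\partial_t\mathsf P_t\|\lesssim h^{-1/20}$. For a solution, let $e_+=\|\mathsf P_t\zeta\|_t^2$ and $e_-=\|\zeta-\mathsf P_t\zeta\|_t^2$. We obtain
\[
\pm(te_\pm'-2\mu_0e_\pm)\ge2c'\Gamma e_\pm-Ch^{-1/20}(e_++e_-).
\]
Since $\Gamma\gg h^{-1/20}$, the condition $e_+\ge e_-$ is preserved forward in time, and it implies $te_+'\ge2\mu_0e_+$.

Take solutions which start in the range of $\mathsf P_t$ at times tending to $0$, normalized by $e_+(1)=1$. They verify $\|\zeta(t)\|_t^2\le2t^{2\mu_0}$ for $t\le1$. A weak limit is a solution with the same bound. It is nonzero because $\mathsf P_1$ has finite rank. Finally $\|w\|_t\lesssim\Gamma t^{\mu_0-1}$ and $\mu_0\ge2$.
\end{proof}

We show next that there are only finitely many unstable directions. The reason is that a given particle spends only a bounded logarithmic time in the shell $|x|\asymp r(t)$. The following weight expresses this. It applies to the self-similar flow and to the flow of Proposition \ref{approx}.

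\begin{lemma}\label{weight}
Let $\ep\in(0,1)$, $R>1$ and $\mathcal C_R=\{R^{-1}\le|x|/r(t)\le R\}$. There is a smooth function $\chi=\chi_0(|x|/r(t))$ with values in $(0,1]$, with $\chi_0$ constant near $0$ and equal to $1$ near $\infty$, such that $\Dt\chi\le0$ and such that along every trajectory of $U$
\[
\int_{t_0}^{t_1}\chi\,(\ep+\mathbf 1_{\mathcal C_R})^2\frac{a^2}{t^2}\,dt\le C\ep^2\int_{t_0}^{t_1}\chi\,a'^2\,dt
\qquad\text{whenever }a(t_0)=0 .
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Take $\chi_0$ nondecreasing, and proportional to the power $\ep^{-2}$ of its argument on $[R^{-1},R]$. Since $t\Dt\log(|x|/r)\le-\frac14$, we have $\chi\mathbf 1_{\mathcal C_R}\le-4\ep^2t\Dt\chi$. For the part in $\mathcal C_R$ we use $a^2\le t\int_{t_0}^ta'^2$ and integrate by parts. For the other part we use Hardy's inequality, which holds with any nonincreasing weight.
\end{proof}

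For $\gamma>0$, let $\cU_\gamma$ be the Banach space of solutions $w$ of \eqref{lin} on $t>0$ such that
\[
\sup_{t\le1}t^{-2\gamma}\int_0^t\|\nabla w\|_{L^2}^2<\infty .
\]
We define the rescaling
\[
(\sR_{t_*}w)(t,x)=t_*^{-\gamma+1/100}\,\frac{t_*}{r(t_*)}\,w(t_*t,r(t_*)x).
\]
It verifies $\int_0^t\|\nabla\sR_{t_*}w\|_{L^2}^2=t_*^{-2\gamma}\int_0^{t_*t}\|\nabla w\|_{L^2}^2$, and it acts as a group on the solutions of \eqref{lin}.

\begin{proposition}\label{finite}
There is $\gamma\in(\frac3{100},\frac4{100})$ such that $\cU:=\cU_\gamma$ is nonzero and finite-dimensional, and has a Euclidean norm $|\cdot|$ for which $|\sR_2\xi|\ge(1+2\ep_1)|\xi|$ with some $\ep_1>0$.
\end{proposition}

\begin{proof}
Let $\gamma'=1/50$. Let $w_j=\nabla^\perp\varphi_j$ be bounded in $\cU_{\gamma'}$ and converge weakly to $0$ in $L^2(0,1;\mathbb H)$. We claim that it converges strongly in $L^2(0,t_1;\mathbb H)$ for every $t_1$.

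For each $t$, the fields $\zeta_j(t)$, and hence $w_j(t)$, tend weakly to $0$ in $\mathbb H$. So $w_j$ and $\varphi_j$ tend to $0$ in $L^2_{loc}$. Let $a_j$ be the integral of $|\nabla w_j|+|w_j|/|x|$ along the trajectories. By \eqref{Lz}, for every $\ep$ there is $R$ such that $|\cL\zeta_j|\le C(\ep+\mathbf 1_{\mathcal C_R})a_j/t$, with $C$ independent of $\ep$. We test \eqref{lin} with $\nabla^\perp(\chi\varphi_j)$, where $\chi$ is given by Lemma \ref{weight}. The terms containing derivatives of $\chi$ tend to $0$; their contribution from small times is uniformly small by \eqref{hardy}. Since $\cV\ge0$,
\[
\iint\chi|\nabla w_j|^2\le\iint\chi|\cL\zeta_j|^2+o(1)\le C\ep^2\iint\chi|\nabla w_j|^2+o(1).
\]
This proves the claim.

It follows that $\limsup\|\sR_{2^n}w_j\|\le2^{n(\gamma'-\gamma)}\sup\|w_j\|$ in the norm of $\cU_{\gamma'}$. Every bounded sequence has a weakly convergent subsequence. So the measure of noncompactness of $\sR_2^n$ is $O(2^{n(\gamma'-\gamma)})$. By \cite{Nus}, the spectrum of $\sR_2$ outside the disc of radius $2^{\gamma'-\gamma}<1$ consists of isolated eigenvalues of finite multiplicity. Changing $\gamma$ multiplies $\sR_2$ by a scalar, so we can arrange that none has modulus one. The space $\cU_\gamma$ consists of the vectors with bounded backward orbit. It is therefore the spectral subspace of the eigenvalues of modulus larger than one. It is nonzero by Proposition \ref{unstable}.
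\end{proof}

Since $\cU$ is finite-dimensional, we can fix a linear map $\Pi$ with values in $\cU$, given by integration against finitely many fields in $C_c^\infty((0,1)\times\R^2)$, which is the identity on $\cU$.

\section{Uniform estimates and end of the proof}\label{sec5}

\paragraph{A family of solutions.}
Let $t_n=2^{-n}$. By truncation and mollification we find linear maps $\mathcal J_N$ from $\cU$ to the odd divergence free fields in $C_c^\infty((0,1)\times(\R^2\setminus\{0\}))$ such that
\[
\mathcal J_N\xi\to\xi\ \text{ in }L^2(0,1;\mathbb H),\qquad
\int_0^t\|\nabla\mathcal J_N\xi\|_{L^2}^2\lesssim t^{2\gamma}|\xi|^2 .
\]
By repeating terms, we may assume that for large $N$ the $C^3$ norm of $\mathcal J_N\xi$ is at most $N|\xi|$, and that $t$, $|x|$ and $1/|x|$ are at least $1/N$ on its support.

Let $N$ be large and $|\xi|\le2$. For $t\le t_N$ we \emph{prescribe} the velocity $u=U+w$, where $\sR_{t_N}w=\mathcal J_N\xi$. We denote by $X$ its flow, and we define $\kappa$ and $F$ as in Lemma \ref{lagr} and \eqref{string}. We have $u(t_N)=U(t_N)$. For $|y|<\sqrt T$, let $\psi(t_N,X(t_N,y),\cdot)$ be the law of
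\begin{equation}\label{smear}
(1-\upsilon\sqrt{t_N})\,q^0(t_N),
\end{equation}
where $q_0$ has law $\psi_0(y,\cdot)$ and $\upsilon$ is independent and uniform on $[1,2]$. For the other labels we take $\psi=M$.

This datum depends continuously on $\xi$ in $L^2\times L^1$, and $\psi/M\le t_N^{-C}$. If $|y|\ge C\sqrt{t_N}$, no dumbbell has yet reached $\partial D$, and \eqref{psi0} remains true. Hence \eqref{log2} is uniformly bounded. As $N\to\infty$ the data converge to $(u_0,\psi_0)$ in $L^2\times L^1$ and in free energy, uniformly in $\xi$.

For $t\ge t_N$, let $(u,\psi)$ be \emph{any weak solution with this datum whose velocity is odd}. We continue $w=u-U$, $X$, $\kappa$, $F$ and $q^0$ accordingly, and we set
\[
\cE(t)^2=\sup_{t'\le t}\|w(t')\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2,\qquad
a(t,y)=\int_0^t\Bigl(|\nabla w|+\frac{|w|}{|x|}\Bigr)(t',X(t',y))\,dt' .
\]
All the constants below are independent of $N$, of $\xi$ and of the solution. We have $\cE(t)\lesssim t^\gamma$ for $t\le t_N$. By \eqref{hardy},
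\begin{equation}\label{aE}
\|a(t)\|_{L^2}\lesssim\sqrt t\,\cE(t).
\end{equation}

Quantities attached to the solution are evaluated at $X(t,y)$, and barred quantities at the label $y$. We call $(t,y)$ \emph{good} if $|y|<\sqrt T$ and $a(t,y)\le a_0$, where $a_0$ is a small constant. The derivative of $\Xb(t)^{-1}X$ is $O(|w|)$. So Proposition \ref{approx}(ii) and the Gronwall lemma give, at good points,
\begin{equation}\label{good}
\frac{|X-\Xb|}{|y|}+|F-\Fb|\lesssim a,\qquad
|\kappa-\kb-\nabla w|+|\Sigma(t,X)-\Sigma(t,\Xb)|\lesssim\lh a .
\end{equation}

We denote by $\cN$ any nonnegative function such that $\int_{t_N}^t\!\int_\Omega\cN\lesssim t^{1/5}$ for all $t\le T$. Note that $t^{1/5}\ll t^{2\gamma}$. By \eqref{free}, \eqref{basic} and \eqref{lhat}, examples are
\[
1,\qquad\cH^2,\qquad t^{-3/4}\lh,\qquad t^{1/4}\lh\,(\lh+|\kappa|+|\tau|).
\]
For the second one we use $\cH^2\lesssim t^{-1/4}+t^{1/4}\cI$.

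\paragraph{The stress along a trajectory.}
Let $z=-\log|q|$ and $\theta=\theta_0(z/t^{1/4})$, where $\theta_0$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define a symmetric operator on matrices by
\[
\sT A=\int_D\theta\,(q\cdot Aq)\,q\otimes q\,\psi\,dq .
\]

\begin{lemma}\label{layer}
For almost every $y$ and for $t\ge t_N$, there is a matrix $\mathsf G=O(t^{1/4})$ such that
\begin{gather}
\tau=\sT\kappa-\partial_t\mathsf G+O\bigl(t^{1/4}(|\kappa|+|\tau|)+t^{-3/4}\bigr),\label{weakstress}\\
(\tau-\sT\kb):(\kappa-\kb)\ge\partial_t(\cH-\kb:\mathsf G)+|\tau-I-\sT\kb|^2-\cN .\label{entr}
\end{gather}
At good points, with $n=q^0/|q^0|$,
\begin{equation}\label{determ}
\beta\,\sT A=\int\theta(q^0)\,(n\cdot An)\,n\otimes n\,d\nu_y+O(t^{1/4}|A|).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=\int_z^\infty\theta\,dz'$. Then $0\le\rho\le2t^{1/4}$, $\nabla_q\rho=\theta q/|q|^2$ and $|\partial_t\rho|+|\Delta_q\rho|\lesssim t^{-3/4}$. We test the Fokker-Planck equation with $\rho\,q\otimes q$, and we use $(1-\theta|q|^2)|\nabla V|\lesssim t^{-1/4}$. This gives \eqref{weakstress} with $\mathsf G=\int\rho\,q\otimes q\,\psi$.

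Let $W=\theta\,q\cdot\kb q$. By \eqref{basic} and the Cauchy-Schwarz inequality,
\[
|\tau-I-\sT\kb|^2\le\int\Bigl|\nabla_q\log\frac\psi M-Wq\Bigr|^2\psi
\le\cI-2\tau:\kb+\sT\kb:\kb+Ct^{-1/4}\lh ,
\]
where we integrated by parts in the cross term. Lemma \ref{lagr} gives $\tau:\kappa=\partial_t\cH+\cI$. Therefore
\[
(\tau-\sT\kb):(\kappa-\kb)\ge\partial_t\cH+|\tau-I-\sT\kb|^2+(\tau-\sT\kappa):\kb-\cN .
\]
We insert \eqref{weakstress} and use $|\partial_t\kb|\lesssim\lh/t$. This proves \eqref{entr}.

The path \eqref{string} solves $\dot q^0=\kappa q^0-lq^0$, where $l\ge0$ vanishes unless $|q^0|=1$. Couple it at the time $t_N$ with the process \eqref{sde} by means of \eqref{smear}. Since $l\,(q-q^0)\cdot q^0\le0$ and $(q^0-q)\cdot\nabla V(q)\le k$, It\^o's formula gives
\[
\frac d{dt}\mathbb E|q-q^0|^2\le2|\kappa|\,\mathbb E|q-q^0|^2+2k+4 .
\]
At good points $\int_0^t|\kappa|$ is bounded, so $\mathbb E|q-q^0|^2\lesssim t$. The integrand of $\sT$ has Lipschitz constant $O(t^{-1/4})$, and the dumbbells of $\psi_*$ stay in $|q^0|\le\frac34$. This proves \eqref{determ}.
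\end{proof}

\paragraph{The relative energy inequality.}
At a good point, let $\mathbf 1_*$ be the indicator function of those $q_0$ for which $|q^0(t')|=1$ at some time $t'\in[t_y,t]$. The mass of the dumbbells which have been taut and have slackened again is measured by
\[
\Delta_*=\int\mathbf 1_*\,(1-\theta(q^0))\,d\nu_y .
\]
At the other points we set $\Delta_*=0$. We also set
\[
B=\bigl(b(t,y)+b(t,X(t,y))\bigr)\frac{\min(a,1)}t .
\]

\begin{proposition}\label{rel}
For almost every $y$ we have, as measures in $t\in(t_N,T)$,
\begin{equation}\label{relin}
(\beta\tau-\Sigma):\nabla w\ge\partial_t\cS+c\bigl(|\beta\tau-\Sigma|^2+\lh^2\Delta_*\bigr)
-\tfrac14|\nabla w|^2-CB^2-\cN ,
\end{equation}
where $\Sigma$ is evaluated at $X$. The function $\cS(t,y)$ and its negative part $\cS_-$ verify
\begin{equation}\label{stor}
\cS^2\lesssim B^2+\cN,\qquad\int_\Omega|\cS(t_N)|\,dy\lesssim t_N^{1/5},\qquad\int_\Omega\cS_-(t)\,dy\lesssim t^{1/5}.
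\end{equation}
\end{proposition}

\begin{proof}
We write $O_*$ for any quantity bounded by $CB+\sqrt\cN$. At all points, $\kappa-\kb=\nabla w+O_*$ and $\Sigma(t,X)=\Sigma(t,\Xb)+O_*$. At good points this is \eqref{good}. At the others, $\kb$, $\nabla U(t,X)$ and both values of $\Sigma$ are themselves $O_*$. In view of \eqref{entr}, it remains to study
\[
\Xi=\beta\,\sT\kb-\Sigma(t,\Xb),
\]
which is $O_*$ if the point is not good.

At a good point we write
\[
\theta(q^0)-\mathbf 1_{t_c\le t}=-\mathbf 1_*(1-\theta)+\bigl[(1-\mathbf 1_*)\theta+\mathbf 1_*-\mathbf 1_{t_c\le t}\bigr].
\]
If $\mathfrak m(t)<-Ca-2t^{1/4}$, then $\theta$, $\mathbf 1_*$ and $\mathbf 1_{t_c\le t}$ all vanish. If $\mathfrak m(t)>Ca$, then $t_c\le t$, and $|F(t)q_0|$ exceeds both $1$ and $\sup_{t'\le t_y}|F(t')q_0|$, so $\mathbf 1_*=1$. In both cases the bracket is zero. Lemma \ref{front}, \eqref{determ} and $|n-\bar n|\lesssim a$ therefore give
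\begin{equation}\label{Xi}
\Xi=-\int\mathbf 1_*(1-\theta)\,\bar e\,n\otimes n\,d\nu_y+O_* .
\end{equation}
In particular $|\Xi|^2\lesssim\lh^2\Delta_*+B^2+\cN$.

Now let $z=-\log|q^0|$ and $Z=\int_0^z(1-\theta)\,dz'$. Where $z>0$ we have $\dot z=-n\cdot\kappa n$. As the layer $\theta\ne0$ widens with time, $\dot Z\le(1-\theta)\dot z$. The function $\mathbf 1_*$ jumps only at a time when $Z=0$, and $\bar e$ is nonincreasing on $[t_y,T]$. If $a_0$ is small, then $n\cdot\kb n\ge\bar e/2$ on this interval. Multiplying \eqref{Xi} by $\kappa-\kb$, we thus find
\[
\Xi:(\kappa-\kb)\ge\partial_t\int\mathbf 1_*\bar eZ\,d\nu_y+c\lh^2\Delta_*-|O_*|\,|\kappa-\kb| .
\]
We add $\beta$ times \eqref{entr} and use Young's inequality. This gives \eqref{relin} with
\[
\cS=\beta\bigl(\cH(t)-\cH(t_N)-\kb:\mathsf G\bigr)+\mathbf 1_{\rm good}\int\mathbf 1_*\bar eZ\,d\nu_y .
\]
Indeed, when a trajectory ceases to be good, $\cS$ jumps downwards.

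We turn to \eqref{stor}. If $\mathbf 1_*=1$, then $z\lesssim a$, because $|\Fb q_0|$ increases on $[t_y,t]$. Also $\cH(t_N)$ is bounded in $L^2(\Omega)$ by \eqref{log2}. This gives the first bound. For $t\le t_N$ we have $|\nabla w|\ll\lh$ and $a\ll1$, so a dumbbell which has become taut stays taut. Thus $\mathbf 1_*Z=0$ at $t_N$, which gives the second bound.

For the third bound we must show that little entropy is lost. The labels $|y|\le t^{1/4}$ lose at most $\int_{|y|\le t^{1/4}}\cH(t_N)\lesssim t^{1/4}$. For the other labels let $\mathsf f=\log(t^{1/4}+\psi(t_N)/M)$. By \eqref{psi0}, its Lipschitz constant is $O(t^{-1/4}\ell^C)$. Jensen's inequality and the continuity equation in $q$ give
\[
\cH(t)\ge\int\mathsf f\,\psi(t)-\log\int e^{\mathsf f}M
\ge\cH(t_N)-t^{1/4}-Ct^{-1/4}\ell^C\int_{t_N}^t(|\kappa|+\sqrt\cI)\,dt' .
\]
By \eqref{free}, the integral of the loss over $\Omega$ is $O(t^{1/4}\ell^C)$.
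\end{proof}

For $t\ge t_N$ the difference $w$ solves
\begin{equation}\label{eqw}
\partial_tw+\nabla p=\dive S,\qquad S=\nabla w+\beta\tau-\Sigma-S',
\end{equation}
where $S'=w\otimes w+U\otimes w+w\otimes U+\Sigma'$. Since $\|U\|_{L^\infty}\lesssim t^{-1/2}\ell^{-2}$, Ladyzhenskaya's inequality gives
\begin{equation}\label{Sprime}
\|S'\|_{L^2((t_N,t)\times\Omega)}\lesssim\cE^2+\cE/\ell+\sqrt t .
\end{equation}
We multiply \eqref{eqw} by $w$, so that the term $w\otimes w$ disappears. By \eqref{relin} and \eqref{aE}, for small $t$,
\begin{equation}\label{gron}
\cE(t)^2+\int_{t_N}^t\!\!\int_\Omega\bigl(|\beta\tau-\Sigma|^2+\lh^2\Delta_*\bigr)
\lesssim\cE(t_N)^2+t^{1/5}+\int_{t_N}^t\cE(t')^2\,\frac{dt'}{t'} .
\end{equation}

\paragraph{Compactness.}
The constant in \eqref{gron} is large. The next proposition shows that actual growth can only take place along $\cU$.

\begin{proposition}\label{comp}
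Consider a sequence of solutions as above, with starting times $t_{N_j}\le T_j\to0$. Assume that $\cE_j(t)\le A_jt^\gamma$ for $t\le T_j$, where $1\le A_j\le\log(1/T_j)$. Then a subsequence of $A_j^{-1}\sR_{T_j}w_j$ converges weakly in $L^2(0,4;\mathbb H)$ to some $w\in\cU$. If $w=0$, then $\cE_j(T_j)=o(A_jT_j^\gamma)$ along this subsequence.
\end{proposition}

\begin{proof}
We take $T_j$ and $r(T_j)$ as units of time and length, and we set
\[
\delta=A_jT_j^{\gamma-1/100},\qquad\iota=r(T_j)^2/T_j=T_j^{1/50}.
\]
By the choice of $\gamma$,
\begin{equation}\label{scales}
\delta^2\ll\iota,\qquad T_j^{1/4}\ll\delta\iota .
\end{equation}
We write the difference of the velocities as $\delta w_j$, so that $w_j$ now denotes the normalized field. We write the stress in \eqref{eqw} as $\delta S_j$. Then $\iota\partial_tw_j+\nabla p=\dive S_j$ after the starting time.

By \eqref{gron}, the squares of the norms of $\nabla w_j$ and $S_j$ in $L^2((0,t)\times\R^2)$ are $O(t^{2\gamma})$ for $t\le4$. Moreover $\iint\lh^2\Delta_*\lesssim\delta^2$ and $\|a(t)\|_{L^2}\lesssim\delta t^{1/2+\gamma}$. By \eqref{Sprime}, the contribution of $S'$ to $S_j$ tends to $0$ in $L^2$. We extract a subsequence such that $w_j\rightharpoonup w$ and such that the rescaled starting times converge. Before their limit, $w_j$ converges strongly to an element of $\cU$, by the definition of $\mathcal J_N$.

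\emph{Step 1: the limit equation.} Let $\zeta$ be the displacement associated with $w$. At good points, \eqref{good} and Taylor's formula give
\[
X-\Xb=\delta\zeta_j+O(a^2|y|),\qquad F-\Fb=\delta F_j+O(a^2),
\]
where $\zeta_j$ and $F_j$ vanish at $t=0$ and solve
\[
\dot\zeta_j=\kb\zeta_j+w_j(t,X),\qquad
\dot F_j=\kb F_j+\bigl(\zeta_j\cdot\nabla\nabla U(t,\Xb)+\nabla w_j(t,X)\bigr)\Fb .
\]
The flows $X$ preserve the measure and converge in measure to the self-similar flow. So the sources converge weakly, and the contribution of small times is uniformly small. Hence, for each $t$, $\zeta_j\rightharpoonup\zeta\circ\Xb$ and $F_j\rightharpoonup(\nabla\zeta\circ\Xb)\Fb$ in $L^2_{loc}$.

Fix a compact set in $\{t>0,\ y\ne0\}$, and suppose that $a$ is below a small constant depending on this set. We compare $\theta(q^0)$ with $\mathbf 1_{|Fq_0|\ge1}$. If $|Fq_0|<1$, they differ only when $\log|Fq_0|\ge-CT_j^{1/4}$, which concerns a mass $O(T_j^{1/4})$. If $|Fq_0|\ge1$, then $\mathbf 1_*=1$, because $\log|\Fb q_0|$ has increased by a fixed amount since $t_y$. So \eqref{determ} gives
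\[
\beta\,\sT=\cV(y,F)+O(\Delta_*+T_j^{1/4}).
\]
We expand $\cV(y,F)\kappa-\Sigma(t,X)$ to first order. The remainder is $O(a^2+a\delta|\nabla w_j|)$, which is $O(\delta^2)$ in $L^1$. So is $\Delta_*|\kappa|$. The labels for which $a$ is not small have measure $O(\delta^2)$, and they also contribute $O(\delta^2)$ in $L^1$.

Let $f_j=S_j-\nabla w_j-\cV\nabla w_j$, where $\cV$ is the self-similar tensor. Using \eqref{weakstress}, we conclude that for every matrix field $\eta\in C_c^\infty(\R^2\setminus\{0\})$, locally in time and after the starting time,
\begin{equation}\label{expans}
\int f_j:\eta\,dx=\int\cL\zeta:\eta\,dx+o_{L^2_t}(1)+O_{L^1_t}(\delta)+\partial_t\,O_{L^\infty_t}(T_j^{1/4}/\delta).
\end{equation}
Thus $f_j\rightharpoonup\cL\zeta$. Since $\iota\to0$, the limit solves \eqref{lin}, and $w\in\cU$.

From now on we assume that $w=0$. Then $\zeta=0$, and the prescribed part of $w_j$ tends to $0$ strongly.

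\emph{Step 2: $w_j\to0$ in $L^2_{loc}$.} We have to exclude oscillations in time. We first localize the pressure, following Wolf \cite{Wol}. We work on a fixed disc of the original domain centered at $0$. There, a singular integral of $S_j$ defines an even function $P_j$ with $\|P_j\|_{L^2}\lesssim\|S_j\|_{L^2}$ such that $\dive S_j-\nabla^\perp P_j$ is a gradient. We set $S_j=P_j=0$ before the starting time. Define $\tilde w_j=\nabla^\perp\varphi_j$ by
\[
\iota\partial_t\nabla\varphi_j=\nabla P_j,\qquad\varphi_j|_{t=0}=0,\qquad\varphi_j(t,0)=0 .
\]
After the starting time, $w_j-\tilde w_j$ is odd and harmonic in the disc. In the original variables the corresponding difference is $O(A_jT_j^\gamma)$ in $H^{-1}$, hence in $C^1$ on a smaller disc. After rescaling it tends to $0$ in $C^1$ on bounded sets. So we may replace $w_j$ by $\tilde w_j$ on bounded sets.

Testing with $\nabla^\perp(\chi\varphi_j)$, where $\chi(t,x)$ is compactly supported in $x$, gives
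\begin{multline}\label{local}
\frac\iota2\frac d{dt}\int\chi|\tilde w_j|^2-\frac\iota2\int\partial_t\chi\,|\tilde w_j|^2+\int\chi S_j:\nabla\tilde w_j\\
=O\Bigl(\int(|S_j|+|P_j|)\bigl(|\nabla\chi||\tilde w_j|+|\nabla^2\chi||\varphi_j|\bigr)\Bigr).
\end{multline}

Denote by a superscript $\ep$ the convolution with an even mollifier at the scale $\ep$ in $x$ and $\ep^2\iota$ in $t$. By the equation for $\varphi_j$, $\tilde w_j-\tilde w_j^\ep=O(\ep)$ in $L^2_{loc}$. For fixed $\ep$, the last two terms of \eqref{expans} become $O(\delta/\sqrt\iota)$ and $O(T_j^{1/4}/(\delta\iota))$ in $L^2_t$ after mollification. So by \eqref{scales}, $f_j^\ep\to0$ in $L^2_{loc}(\{t>0,\ |x|>2\ep\})$.

The identity \eqref{local} also holds for the mollified fields. We apply it with $\chi=\chi_1(t)\chi_R(x)$. Here $\chi_1\ge0$ belongs to $C_c^\infty(0,4)$. The function $\chi_R\ge0$ is radial, equals $1$ on $R^{-1}\le|x|\le R$, is supported in $R^{-2}\le|x|\le R^2$, and verifies $|x||\nabla\chi_R|+|x|^2|\nabla^2\chi_R|\lesssim1/\log R$. On the support of $\chi$, the tensor $\cV$ is nonnegative and uniformly continuous. Using \eqref{hardy} we get
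\[
\limsup_{\ep\to0}\limsup_{j\to\infty}\iint\chi_1\chi_R|\nabla\tilde w_j^\ep|^2\lesssim\frac1{\log R}.
\]
We use \eqref{hardy} once more and let $R\to\infty$. It follows that $\tilde w_j\to0$ in $L^2_{loc}((0,4)\times\R^2)$. By interpolation with the bound on $\nabla\tilde w_j$, the same holds for $\varphi_j$.

\emph{Step 3: $\nabla w_j\to0$.} Let $\ep>0$. Choose $R$ such that $b\le\ep$ outside $\mathcal C_{R/4}$ for large $j$, and let $\chi$ be the weight of Lemma \ref{weight}. We add the energy equality for \eqref{eqw} to the identity \eqref{local} written for $\chi-1$, and we integrate up to $t=1$. The terms containing derivatives of $\chi$ tend to $0$. For $t\ge t_0>0$ this follows from Step 2, and by \eqref{hardy} their contribution from $t\le t_0$ is $O(t_0^{2\gamma})$.

We then insert \eqref{relin}, multiplied by $\chi(t,X)$, and integrate the term $\partial_t\cS$ by parts. The derivative of $\chi(t,X)$ is $\Dt\chi+\delta w_j\cdot\nabla\chi$. The first part is nonpositive and $O(1/t)$, so it only requires the bound on $\cS_-$ in \eqref{stor}. The same is true for the boundary terms. The second part contributes $o(1)$, by the $L^2$ bound on $\cS$ and Step 2. We arrive at
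\begin{equation}\label{cacc}
\int_0^1\!\!\int\chi|\nabla w_j|^2\le\frac C{\delta^2}\int_0^1\!\!\int\chi(t,X)B^2\,dy\,dt+o(1),
\end{equation}
where $C$ does not depend on $\ep$.

Lemma \ref{weight} concerns the trajectories $\Xb$, so we compare them with $X$. The rescaled domain has size $O(1/r(T_j))$. Hence $\|w_j\|_{L^p}\lesssim r(T_j)^{-2/p}\|\nabla w_j\|_{L^2}$ for all $p<\infty$. Also $|X-\Xb|\lesssim\delta\int_0^t|w_j(t',X)|\,dt'$ for almost all labels. The labels with $\sup_{t\le1}|X-\Xb|>\sqrt\delta$ thus have measure $O(\delta^{p/2}r(T_j)^{-2})$, which is $o(\delta^2)$ for large $p$. Their contribution to \eqref{cacc} from $t\ge t_0$ is $o(1)$.

For the other labels, for $t\ge t_0$ and large $j$, we have
\[
\tfrac12\le\frac{\chi(t,X)}{\chi(t,\Xb)}\le2,\qquad
B\lesssim\bigl(\ep+\mathbf 1_{\mathcal C_R}(t,\Xb)\bigr)\frac at .
\]
We apply Lemma \ref{weight} to $a-a(t_0)$, and then \eqref{hardy} with the radial weight $\chi$. The times $t\le t_0$ and the term $a(t_0)$ contribute $O(t_0^{2\gamma})$. Therefore
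\[
\iint\chi|\nabla w_j|^2\le C\ep^2\iint\chi|\nabla w_j|^2+Ct_0^{2\gamma}+o(1).
\]
We fix $\ep$ small, and let $j\to\infty$ and then $t_0\to0$. As $\chi$ is bounded from below, $\nabla w_j\to0$ in $L^2((0,1)\times\R^2)$. It follows that $B/\delta\to0$ in $L^2$. The energy equality and \eqref{relin}, now without weight, give $\cE_j(T_j)=o(A_jT_j^\gamma)$.
\end{proof}

\paragraph{The unstable coordinates.}
We return to the original variables. For $n\le N$ we set $\xi_n=\Pi\sR_{t_n}w\in\cU$. In particular $\xi_N=\Pi\mathcal J_N\xi$, and $\Pi\mathcal J_N$ tends to the identity.

\begin{proposition}\label{step}
There is $n_0$ such that, if $N\ge n\ge n_0$ and $|\xi_i|\le1$ for $n\le i\le N$, then
\[
|\xi_{n-1}-\sR_2\xi_n|\le\ep_1 .
\]
\end{proposition}

\begin{proof}
We first claim that there is $A$ such that, for large $n$, the hypothesis implies $\cE(t)\le At^\gamma$ for $t\le t_n$. Otherwise, for each large $j$ there are $n_j\ge2j$, a solution verifying the hypothesis, and a first time $T_j\in(t_{N_j},t_{n_j}]$ at which $\cE_j(T_j)=jT_j^\gamma$. Proposition \ref{comp} applies with $A_j=j$ and gives a limit $w\in\cU$. Choose $i$ with $t_i\le T_j<2t_i$. Since $|\xi_i|/j\to0$, we get $\Pi\sR_{t_*}w=0$ for some $t_*\in[\frac12,1]$. So $w=0$, and then $\cE_j(T_j)=o(jT_j^\gamma)$. This is a contradiction.

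Suppose now that the conclusion fails along a sequence $n_j\to\infty$. We apply Proposition \ref{comp} with $A_j=A$ and $T_j=t_{n_j}$. Along a subsequence, $\xi_{n_j}\to Aw$ and $\xi_{n_j-1}\to A\sR_2w$ for some $w\in\cU$. This is again a contradiction.
\end{proof}

\paragraph{End of the proof.}
Assume that alternative (b) of Theorem \ref{precise} is false. Then, for all large $N$ and all $|\xi|\le2$, the velocity of a weak solution starting from our datum at the time $t_N$ is unique. The system and the datum are invariant under
\[
(u(x),\psi(x,q))\mapsto(-u(-x),\psi(-x,q)).
\]
So this velocity is odd, and the results of this section apply. By Theorem \ref{masm} and uniqueness, it depends continuously on $\xi$ for the weak topology. Hence each $\xi_n$ is a continuous function of $\xi$.

We conclude by a shooting argument of Wa\.zewski type. For $n_0\le n\le N$, consider the open set
\[
\mathcal O_n=\{\xi\in\cU:\ |\xi|<2,\ |\xi_i|<1\text{ for }n\le i\le N\}.
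\]
If $N$ is large, its closure lies in $|\xi|<2$. On this closure we have
\[
|\xi_{i-1}-\sR_2\xi_i|\le\ep_1\quad\text{for }n\le i\le N,
\]
by Proposition \ref{step}. If $|\xi_i|=1$, the whole segment from $\sR_2\xi_i$ to $\xi_{i-1}$ therefore lies outside the closed unit ball. It follows that $|\xi_n|=1$ on $\partial\mathcal O_n$.

We claim that the Brouwer degree $\deg(\xi_n,\mathcal O_n,\xi^*)$ is $\pm1$ for all $|\xi^*|<1$. This is true for $n=N$, where the map is linear and invertible. If it is true for some $n>n_0$, then excision and the homotopy along the above segments give
\[
\deg(\xi_{n-1},\mathcal O_{n-1},\xi^*)=\deg(\xi_{n-1},\mathcal O_n,\xi^*)
=\deg(\sR_2\xi_n,\mathcal O_n,\xi^*)=\pm\deg(\xi_n,\mathcal O_n,\sR_2^{-1}\xi^*).
\]
The claim follows by induction.

Fix $\xi^*$ in the open unit ball of $\cU$. For every large $N$ we have found a weak solution on $t\ge t_N$ with $\xi_{n_0}=\xi^*$. We translate it in time by $t_N$ and let $N\to\infty$. The data converge to $(u_0,\psi_0)$. Theorem \ref{masm} provides a global weak solution with this datum such that
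\[
\Pi\sR_{t_{n_0}}(u-U)=\xi^* .
\]
Different values of $\xi^*$ give different velocities, and $\cU\ne\{0\}$. So alternative (a) holds, and Theorem \ref{precise} is proved. In both alternatives we obtain a datum with the properties required in Theorem \ref{main}. The equality \eqref{free} holds by Lemma \ref{lagr}. \qed

\section{Final remarks}

First, we explain the hypotheses. The constant $\beta$ has to be large because the strut must be about $h^{-3}$ times more viscous than the solvent, while the polymer can only supply a viscosity $O(\beta)$. This regime is opposite to that of \cite[Theorem 1]{BCIP}. We do not know whether weak solutions are unique for small $\beta$. The symmetry of $\Omega$ serves only to work with odd velocities, which keeps the strut at the origin and gives \eqref{hardy}. The construction has no corotational counterpart, since a rotation does not stretch the dumbbells.

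Second, our data are not smooth. In $\psi_0$, the dumbbells located at $y$ come within a distance of order $\log^{-2}|y|$ of their maximal length, and their distribution varies at every scale around the origin. Theorem \ref{main} is therefore consistent with the uniqueness of strong solutions, and it does not decide whether smooth data remain smooth. It shows that the free energy class, in which global existence is known, is not a class of well-posedness for the planar FENE model, even near equilibrium and even if the free energy equality is imposed.

\end{document}
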